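\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\C{{\bf C}}\def\F{{\bf F}}\def\A{{\bf A}}
\def\Ai{{\bf A}^{]\infty[}}\def\Aidu{{\bf A}^{]\infty[,*}}\def\cZ{\widehat{\bf Z}}
\def\Qbar{\overline{\bf Q}}\def\O{\mathscr O}\def\GG{\mathbb G}\def\TT{\mathbb T}
\def\tA{\widetilde{\bf A}}\def\tD{\widetilde D}\def\K{\mathscr K}\def\V{{\bf V}}
\def\H{\mathscr H}\def\B{\mathscr B}\def\P{\mathscr P}\def\W{\mathscr W}
\def\hH{\widehat H}\def\hM{\widehat M}\def\m{\mathfrak m}\def\p{\mathfrak p}
\def\St{{\rm St}}\def\hSt{\widehat{\rm St}}\def\cl{{\rm cl}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Spec}{Spec}
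\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ad}{ad}
\def\mat#1#2#3#4{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\begin{document}
\title{The factorization of completed cohomology without residual hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Kirillov functor of the completed cohomology of modular curves, integrally,
for every prime $p$ and every maximal ideal of the Hecke algebra, Eisenstein or not.
This removes the genericity hypothesis from the integral factorization of Colmez and Wang.
It also yields Emerton's local-global compatibility conjecture for every promodular
absolutely irreducible representation. We then deduce from theorems of Pan and Zhang that,
for odd $p$, every odd absolutely irreducible representation is promodular. Together with a
recent result for $p=2$, this gives the whole conjecture.
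\end{abstract}
\maketitle

\section*{Introduction}

This paper grew out of a remark on the Kirillov model that Colmez and Wang \cite{CW} attach
to completed cohomology. A class in its kernel defines a covering of a modular curve whose
functions have integral $q$-expansions, and such coverings are now known to be congruence
coverings. The model is therefore always injective. The main task is to identify its image,
including when there is no Galois representation over the Hecke algebra.

\subsection{The factorization of completed cohomology}
\subsubsection{The module $M$}
Let $L/\Q_p$ be finite, with ring of integers $\O$. Put $\GG={\bf GL}_2$, $G=\GG(\Q_p)$,
$P=\mat{\Q_p^*}{\Q_p}01$, $U=\mat1{\Q_p}01$, $a(x)=\mat x001$ and $u(b)=\mat1b01$.
Fix a finite set of primes $S=\{p\}\sqcup\Sigma$, and assume $\mu_\ell\subset L$ for
$\ell\in\Sigma$. Let
$$H_S=\varinjlim_N H^1_{\text{\'et}}(Y(N)_{\Qbar},L/\O),$$
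where $N$ runs over the integers supported in $S$. Let $\TT_S$ be the Hecke algebra away from
$S$, let $\m$ be \emph{any} maximal ideal of it, and let $T=\TT_{S,\m}$. Let $E$ be the closed
subalgebra of $\End(H_{S,\m})$ generated by $T$ and $G_{\Q,S}$, and let
$E^\vee=\Hom^{\rm cont}_\O(E,L/\O)$.

The Kirillov functor of a smooth representation $X$ of $\GG(\Q_\ell)$, $\ell\ne p$, is
$$\Phi_\ell(X)=\Big\{v\in X\ \text{fixed by }\mat{\Z_\ell^*}{\Z_\ell}01,\quad
\sum\nolimits_{i=0}^{\ell-1}u(i/\ell)v=0\Big\}.$$
Write $\Phi$ for the composite of the $\Phi_\ell$, $\ell\in\Sigma$, and put
$M=\Phi(H_{S,\m})$. This is an $E[G]$-module.

\subsubsection{The factorization}
Let $\tA=W(\C_p^\flat)$, $\tA^+=W(\O_{\C_p^\flat})$, $\tA^-=\tA/\tA^+$, and
$\H={\rm Gal}(\Qbar_p/\Q_p(\mu_{p^\infty}))$. For a discrete torsion $\O[G_{\Q_p}]$-module $W$,
put
$$\K(W)=(\tA\otimes_{\Z_p}W)^{\H}\big/(\tA^+\otimes_{\Z_p}W)^{\H}.$$
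This is Colmez's $P$-module $\tD/\tD^+$. We let $G_{\Q_p}$ act on $E^\vee$ by left translation
and $E$ by right translation.

\begin{theo}\label{A}
For all $p$, $S$ and $\m$, the Kirillov model induces an isomorphism of $E[P]$-modules
$$\kappa:M\xrightarrow{\ \sim\ }\K(E^\vee).$$
\end{theo}

If $\m$ is non-Eisenstein, then $E=\End_T(\rho_T)$ for a representation
$\rho_T:G_{\Q,S}\to{\bf GL}_2(T)$, and the theorem reads $M\cong\rho_T\otimes_T\K(\rho_T^\vee)$.
In the notation of \cite{CW}, we also obtain the following.

\begin{theo}\label{A'}
For every $p$ and every non-Eisenstein $\m$, the isomorphism $\iota_T$ of
\cite[th.~0.2]{CW} is integral: it identifies $\rho_T\otimes_T\Pi(\rho_T^\diamond)$ with the
lattice of integral classes in $L\otimes_\O H^1[\rho_T]$.
\end{theo}

\begin{rema}
(i) Factorizations of this kind are due to Emerton \cite{Em3}, for non-Eisenstein $\m$ under
restrictions on $\overline\rho_T|_{G_{\Q_p}}$; see also \cite{JNW}. Colmez and Wang treat
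every non-Eisenstein $\m$ after inverting $p$. Their integral statement excludes the case
where $\overline\rho_T|_{G_{\Q_p}}$ is scalar and, for $p=2$, the case where it is irreducible.

(ii) The algebra $E$ depends only on the pseudo-character $t:G_{\Q,S}\to T$
(Lemma~\ref{hecke}). For Eisenstein $\m$, the bimodule $E^\vee$ takes the place of the missing
tensor product $\rho_T\otimes_T\rho_T^\vee$.

(iii) We do not revisit the factorization of the Beilinson--Kato system.
\end{rema}

\subsection{Local-global compatibility}
Let $\hH=\varinjlim_{K^p}\hH(K^p)$ be completed cohomology with coefficients in $L$.
Let $\rho:G_{\Q,S}\to{\bf GL}_2(L)$ be continuous and absolutely irreducible. We call $\rho$
\emph{promodular of level $S$} if $\tr\rho=x\circ t$ for a continuous homomorphism
$x:\TT_S\to\O$, and \emph{promodular} if this holds after enlarging $S$. The local
correspondences $\Pi_p$ and $\Pi_\ell^\cl$ are those of \cite{CW}; they are recalled in
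\S\S\,\ref{conv} and~\ref{llc}.

\begin{theo}\label{B}
If $\rho$ is absolutely irreducible and promodular, there is an isomorphism of representations
of $\GG(\Ai)$
\begin{equation}\label{lg}
\Hom_{G_\Q}(\rho,\hH)\cong\Pi_p(\rho^*)\otimes\big(\otimes'_{\ell\ne p}\Pi_\ell^\cl(\rho^*)\big).
\end{equation}
\end{theo}

\begin{theo}\label{C}
If $p$ is odd, every odd absolutely irreducible $\rho:G_{\Q,S}\to{\bf GL}_2(L)$ is promodular
of level $S$.
\end{theo}

For $p=2$, the preprint \cite{OA} shows that every such $\rho$ is promodular. We thus obtain
Emerton's conjecture \cite[conj.~1.1.1]{Em2}, in the form given in \cite[rem.~0.4]{CW}.

\begin{coro}\label{D}
For every $p$, the isomorphism \eqref{lg} holds for every odd absolutely irreducible
$\rho:G_\Q\to{\bf GL}_2(L)$ that is unramified outside a finite set.
\end{coro}

\begin{rema}
(i) In \cite{Em3} and \cite{CW}, the isomorphism \eqref{lg} is obtained for residually
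irreducible $\rho$, with exceptions. Pan \cite{Pan2} and Pa\v sk\=unas--Tung \cite{PT} allow
residually reducible $\rho$, and determine the constituents at $p$ but not their
multiplicities. Theorem~\ref{B} has no exception. In particular, it covers the points called
pathological in \cite{CW}.

(ii) Theorem~\ref{C} was known in many cases, by work of B\"ockle \cite{Bo}, Emerton
\cite{Em3} and others. In the residually reducible case, Zhang \cite{Zh2} proves it when the
ratio of the two residual characters is not the mod~$p$ cyclotomic character or its inverse
at $p$. That paper leaves open some cases at $p=3$, even in weight one.

(iii) The proof of Theorem~\ref{C} uses two results from Zhang's preprints \cite{Zh1,Zh2} as
black boxes; they are stated as (FM) and (Fin) in \S\,\ref{inputs}. Corollary~\ref{D} depends
on these preprints for odd $p$, and on \cite{OA} for $p=2$. Theorems \ref{A}, \ref{A'}
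and~\ref{B} use none of the three.
\end{rema}

\subsection{Kirillov models}
The map $\kappa$ is made from the functional $\alpha$ of \cite{CW}, a first Fourier coefficient
for \'etale classes, by $\kappa(v)(e)=\alpha(ev)$. Three facts give Theorem~\ref{A}.

$\bullet$ $\kappa$ is injective. This follows from the unbounded denominators theorem of
Calegari, Dimitrov and Tang \cite{CDT}.

$\bullet$ A $P$-submodule of $(\tA^-\otimes W)^\H$ without $U$-coinvariants is $\K(W')$ for some
$W'\subset W$. This is an elementary dual form of Colmez's results on the mirabolic
\cite{Co1}.

$\bullet$ For the image of $\kappa$ one has $W'=E^\vee$, by the density of supercuspidal points
\cite{EP2}.

No explicit reciprocity law is needed. Theorem~\ref{A} determines the left side of \eqref{lg}
up to constituents that are finite dimensional at some place. We recover these from a
cohomological vanishing at $p$, and from Mazur's principle at $\ell\ne p$.

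\subsection{What is where}
$\bullet$ Chapters \ref{prelim} and \ref{local} contain the global and local preliminaries.

$\bullet$ Chapter \ref{kir} proves that the Kirillov model is injective, and Chapter
\ref{facto} proves Theorems \ref{A} and \ref{A'}.

$\bullet$ Chapter \ref{eigen} proves Theorem~\ref{B}, and Chapter \ref{pro} proves
Theorem~\ref{C}.

\section{Preliminaries}\label{prelim}
This chapter fixes normalizations and collects what we need about completed cohomology.

\subsection{Normalizations}\label{conv}
Let $\epsilon_\A:G_\Q\to\cZ^*$ be the cyclotomic character and $\epsilon$ its $p$-component.
Class field theory identifies $\epsilon|_{G_{\Q_p}}$ with $x\mapsto x|x|$. The functions on the
tower of modular curves have $q$-expansions in $\bigcup_N\Q(\mu_\infty)((q^{1/N}))$. As in
\cite[\S\,9.1]{CW}, $a(\epsilon_\A(\sigma))$ acts as $\sigma$ on the coefficients, and
\begin{equation}\label{qact}
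a(n)q^i=q^{i/n}\quad(n\in\Q_{>0}),\qquad u(b)q^i={\bf e}(bi)q^i\quad(b\in\Ai),
\end{equation}
where ${\bf e}:\Ai\to\mu_\infty$ is a character with kernel $\cZ$.

The correspondence $\Pi_\ell^\cl$ sends the Tate module of a Tate curve to the Steinberg
representation $\St$. Its values are irreducible, except that
$\Pi_\ell^\cl(\eta\oplus\eta\epsilon)$ is the principal series with subobject $\St\otimes\eta$
and quotient $\eta\circ\det$.

\subsection{Completed cohomology}
For $A=\O/p^n$ or $L/\O$, put $H(K^p,A)=\varinjlim_{K_p}H^1(Y(K^pK_p)_{\Qbar},A)$ and
$H(A)=\varinjlim_{K^p}H(K^p,A)$. Let $K_m=1+p^m{\bf M}_2(\Z_p)$. The curve $Y(K^pK_2)(\C)$ has
the homotopy type of a finite graph, so there is an exact sequence of $K_2$-modules
\begin{equation}\label{graph}
0\to H^0(K^p,A)\to\mathscr C(K_2,A)^b\to\mathscr C(K_2,A)^c\to H(K^p,A)\to0 .
\end{equation}
The same holds for the Banach spaces $\hH^0(K^p)$ and $\hH(K^p)$. We use the following
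consequences.

$\bullet$ $H(K^p,L/\O)$ is admissible. It is the quotient of $\hH(K^p)$ by its unit ball.

$\bullet$ $u(p^2)-1$ is surjective on $H(K^p,A)$, where $p^2\in\Q_p$.

$\bullet$ The Hochschild--Serre differential $H^1(K_2,\hH(K^p))\to H^3(K_2,\hH^0(K^p))$ is a
Hecke-equivariant isomorphism.

The map $H_S\to H(L/\O)$ is injective. Indeed, by inflation--restriction its kernel consists of
homomorphisms from $\prod_{q\notin S}{\bf SL}_2(\Z_q)$ to a $p$-primary group, and the
abelianization of ${\bf SL}_2(\Z_q)$ is a $q$-group. We write $\hH_S$ for the union of the
$\hH(K^p)$ with $K^p$ maximal outside $S$.

The smooth vectors of $\hH$ are $\varinjlim_KH^1(Y(K)_{\Qbar},L)$. After extension of scalars,
the locally algebraic vectors are the direct sum of an Eisenstein part and of the
$\rho_\pi\otimes\pi^{\rm alg}$, for $\pi$ cuspidal cohomological
(\cite{Em1,Em2}, \cite[chap.~7]{CW}). Here $\rho_\pi$ is absolutely irreducible and de Rham
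at $p$. By Carayol and Saito, $\pi_\ell$ corresponds to the Weil--Deligne representation of
$\rho_\pi^*$ at every $\ell$, including $p$. Let $\mathscr X^+$ be the set of $\pi$ that are
unramified outside $S$ and supercuspidal at $p$. For $\pi\in\mathscr X^+$, the restriction
$\rho_\pi|_{G_{\Q_p}}$ is absolutely irreducible. Let $\hH_\pi\subset\hH_S$ be the $L$-subspace
defined by the conjugates of $\rho_\pi\otimes\pi^{\rm alg}$.

The next argument comes from \cite{CDP,EP2}.

\begin{lemm}\label{dense}
{\rm (i)} Let $K$ be a compact open subgroup of ${\bf GL}_2(\Q_p)$ or ${\bf PGL}_2(\Q_p)$, and
$\tau\ne0$ a finite-dimensional smooth representation of $K$. The matrix coefficients of the
$\tau\otimes W$, with $W$ algebraic, span a dense subspace of $\mathscr C(K,L)$.

{\rm (ii)} $H_S$ is the sum of the images of the $\hH_\pi$, for $\pi\in\mathscr X^+$.
\end{lemm}
\begin{proof}
Algebraic functions are dense, so the closure in (i) is a closed ideal. It has no common zero,
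so it is everything. For (ii), take $K=\GG(\Z_p)$ and $\tau$ a cuspidal representation of
$\GG(\F_p)$. By \eqref{graph}, $\hH(K^p)$ is a quotient of a power of $\mathscr C(K,L)$. By (i),
the locally algebraic vectors with supercuspidal smooth part are dense in it. A dense subspace
surjects onto the quotient by the unit ball.
\end{proof}

\subsection{Hecke algebras}
Let $T_q$ and $S_q$, $q\notin S$, be the usual double coset operators. The Eichler--Shimura
relation gives continuous maps $t,s:G_{\Q,S}\to\TT_S$, with $s$ a character, such that
\begin{equation}\label{ES}
\sigma^2-t(\sigma)\sigma+s(\sigma)=0\quad\text{on }H_S .
\end{equation}
Their values generate $\TT_S$ topologically, and the centre of $\GG(\Ai)$ acts by
$(\epsilon s)^{-1}$. Every vector of $H_{S,\m}$ generates a finite $E$-module, so $E$ is
profinite.

\begin{lemm}\label{hecke}
Let $\rho:G_{\Q,S}\to{\bf GL}_2(L)$ be absolutely irreducible.

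{\rm (i)} $E$ embeds in $\prod_{\pi}\End(\rho_\pi)$, where $\pi\in\mathscr X^+$ belongs to $\m$.
The trace extends continuously to $t:E\to T$, and the form $t(ee')$ is nondegenerate.

{\rm (ii)} If $\tr\rho=x\circ t$ with $x:T\to\O$, then $\rho$ is a continuous $E$-module.

{\rm (iii)} If $\B_S=\Hom_{G_\Q}(\rho,\hH_S)$ is nonzero, then $\rho$ is promodular of level $S$,
and $\TT_S$ acts on $\B_S$ through the corresponding $x$.

{\rm (iv)} The operator $\theta_q=T_q^2-(q+1)^2S_q$ kills $H^0$. If $\tr\rho=x\circ t$, then
$x(\theta_q)\ne0$ for some $q\notin S$.
\end{lemm}
\begin{proof}
(i) The embedding follows from Lemma~\ref{dense}. The trace on the product is continuous and
maps the dense subalgebra $T[G_{\Q,S}]$ into the compact ring $T$. It is nondegenerate in each
factor.

(ii) Choose $\tau_i\in G_{\Q,S}$ whose images form a basis of $\End(\rho)$, and define $\rho(e)$
by $\tr(\rho(e)\rho(\tau_i))=x(t(e\tau_i))$. This is a continuous extension of the action of
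$T[G_{\Q,S}]$.

(iii) For $f\in\B_S$, put $f_1=(t(\sigma)-\tr\rho(\sigma))f$ and
$f_2=(s(\sigma)-\det\rho(\sigma))f$. By \eqref{ES}, $f_1\circ\rho(\sigma)=f_2$. If $\rho(\sigma)$
is not scalar, Schur's lemma gives $f_1=f_2=0$. Such $\sigma$ generate the group, so $f_2=0$ for
all $\sigma$, and then $f_1=0$ too.

(iv) The group $\GG(\Ai)$ acts on $H^0$ through the determinant, which gives the first claim.
If $x(\theta_q)=0$ for all $q$, Chebotarev's theorem gives
$\tr\End(\rho)=2+\epsilon+\epsilon^{-1}$. As $\End(\rho)$ is semisimple, this contradicts
Schur's lemma.
\end{proof}

\subsection{The Kirillov functor}
Let $e_\ell$ be the idempotent of the pro-$\ell$ group $\mat{1+\ell\Z_\ell}{\ell^{-1}\Z_\ell}01$
attached to a nontrivial character of $\ell^{-1}\Z_\ell/\Z_\ell$. Then
$\sum_{x\in\F_\ell^*}a(x)e_\ell$ is a projector onto $\Phi_\ell$, so $\Phi_\ell$ is exact. In
characteristic $0$, $\Phi_\ell$ is isomorphic to the functor of Whittaker coinvariants, and
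$\Phi_\ell(\pi_\ell)$ is the line spanned by the Kirillov function ${\bf 1}_{\Z_\ell^*}$.

\begin{lemm}\label{adm}
$M$ is a $G$-equivariant direct summand of $H(K^p,L/\O)$ for some $K^p$. In particular it is
admissible and divisible, and $(u(p^2)-1)M=M$.
\end{lemm}
\begin{proof}
Wild inertia at $\ell$ is pro-$\ell$, so the Swan conductor of $\rho_\pi$ at $\ell$ depends only
on $\m$. Hence the conductor $c$ of $\pi_\ell$ is bounded. The function ${\bf 1}_{\Z_\ell^*}$ is a
combination of the translates of the new vector by $a(\ell^{-i})$, $0\le i\le2$, so it is fixed
by the principal congruence subgroup of level $\ell^{c+2}$. By Lemma~\ref{dense}, $M$ is fixed by
an open subgroup of $\prod_{\ell\in\Sigma}\GG(\Z_\ell)$, which we may take of order prime to $p$.
The projectors above and the idempotent of $\m$ give the splitting.
\end{proof}
We write $\hM\subset\hH(K^p)$ for the corresponding Banach space.

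\section{The $p$-adic local Langlands correspondence}\label{local}
In this chapter we classify the $P$-submodules of $(\tA^-\otimes W)^\H$, and recall the
properties of Colmez's functor.

\subsection{The $P$-module $\K(W)$}
Let $F=\widehat{\Q_p(\mu_{p^\infty})}{}^\flat$, so that $\H=G_F$, and let
$\xi=({\bf e}(p^{-k}))_k\in\O_F$, with $p^{-k}\in\Q_p$. An element
$\mat{p^k\epsilon(\sigma)}b01$ of $P$ acts on $(\tA^-\otimes W)^\H$ and on its submodule $\K(W)$
by $[\xi^b]\varphi^k\sigma$. For a $P$-module $N$, let $N(U)$ be the span of the $(u-1)N$,
$u\in U$. We use three simple facts.

$\bullet$ $\tA^-\otimes W$ has no nonzero $U$-invariants, since $|\xi^{1/p^k}-1|\to1$.

$\bullet$ The $[\xi^b]$ span a dense subring of $W(\O_F)$. Hence every $U$-stable submodule of
$\tA^-\otimes W$ is a $W(\O_F)$-module.

$\bullet$ By Hilbert's theorem 90, $(\tA\otimes W)^\H$ is an exact functor of $W$ and spans
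$\tA\otimes W$. So $\K$ preserves surjections and $\tA^+\K(W)=\tA^-\otimes W$. Moreover
$[\xi]-1$ is a unit of $W(F)$, so $\K(W)(U)=\K(W)$.

\begin{lemm}\label{sub}
If $W$ is a torsion $\Z_p$-module, every $\varphi$-stable $\tA^+$-submodule $N$ of
$\tA^-\otimes W$ is $\tA^-\otimes W'$ for a unique $W'\subset W$.
\end{lemm}
\begin{proof}
Divide by the largest $W'$ with $\tA^-\otimes W'\subset N$. It then suffices to show that a
nonzero $N$ contains $\tA^-\otimes w$ for some $w\ne0$. Take a nonzero element of $N$ killed by
$p$. Write it as $\sum_{i=1}^rx_i\otimes w_i$, with $w_i\in W[p]$ nonzero and
$x_i\in\C_p^\flat$ linearly independent over $\F_p$ modulo $\O_{\C_p^\flat}$.

Let $Y$ be the $\F_p$-span of $x_2,\dots,x_r$. Its nonzero elements have norm $>1$, so the
additive polynomial $Q(X)=X\prod_{y\in Y,\,y\neq0}(1-X/y)$ has integral coefficients. Hence $N$
contains $\sum_iQ(x_i)\otimes w_i=Q(x_1)\otimes w_1$. Let $x$ have minimal norm in $x_1+Y$. Then
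$|y-x|\ge|y|$ for all $y\in Y$, so $|Q(x_1)|=|Q(x)|\ge|x|>1$. The $\varphi^k(Q(x_1))$ therefore
generate $\C_p^\flat/\O_{\C_p^\flat}$, and $N\supset\tA^-\otimes w_1$.
\end{proof}

\begin{prop}\label{desc}
Let $W$ be a discrete torsion $\O[G_{\Q_p}]$-module, and let $N\subset(\tA^-\otimes W)^\H$ be an
$\O[P]$-submodule. Then $\tA^+N=\tA^-\otimes W'$ for a subrepresentation $W'$ of $W$, and
$N(U)=\K(W')$.
\end{prop}
\begin{proof}
Lemma~\ref{sub} gives $W'$, which is stable under $\O[G_{\Q_p}]$ by uniqueness. We claim that
\begin{equation}\label{alm}
([\xi^b]-1)y\in N\cap\K(W')\quad\text{for all }y\in(\tA^-\otimes W')^\H,\ b\in\Q_p.
\end{equation}
This suffices, since it gives $N(U)\subset\K(W')=([\xi]-1)\K(W')\subset N$.

Write $y=\sum a_in_i$ with $a_i\in\tA^+$ and $n_i\in N$, and lift $y$ to
$\tilde y\in\tA\otimes W'$. By density, we may assume that $a_i\in W(\O_{F'})$ and that
$\tilde y$ is fixed by $G_{F'}$, for a finite Galois extension $F'/F$. The ideal
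$\Tr(\O_{F'})$ is nonzero and stable under $p$-th roots, so $\Tr(\m_{F'})=\m_F$. By successive
approximation, $\Tr:W(\m_{F'})\to W(\m_F)$ is onto. Choose $c$ with $\Tr c=[\xi^b]-1$. As $y$ and
the $n_i$ are $\H$-invariant,
$$\Tr(c)y=\sum\nolimits_i\Tr(ca_i)n_i\in N.$$
This element is also the image of $\sum_{h\in{\rm Gal}(F'/F)}h(c\tilde y)\in(\tA\otimes W')^\H$.
This proves \eqref{alm}.
\end{proof}

\begin{coro}\label{ff}
If $\K(W_1)\cong\K(W_2)$ as $\O[P]$-modules, then $W_1\cong W_2$.
\end{coro}
\begin{proof}
By Proposition~\ref{desc}, the graph of the isomorphism is $\K(W')$ with
$W'\subset W_1\oplus W_2$. Since $\K(W'')$ determines $W''\subset W_i$, the submodule $W'$ meets
each $W_i$ trivially and maps onto it.
\end{proof}

\subsection{Colmez's functor}\label{llc}
Fix a unitary central character $\delta$. Banach representations are admissible and unitary,
with central character $\delta$. We use the following results, valid for all $p$.

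(L1) Colmez's functor $\V$ is exact on smooth representations of finite length on torsion
$\O$-modules. If such a $\Pi$ has no ${\bf SL}_2(\Q_p)$-invariants, then
$\Pi(U)\cong\K(\V(\Pi))$. Indeed $\K(\V(\Pi))$ embeds in $\Pi$ with finite cokernel, by
\cite[cor.~II.2.9, th.~IV.4.7]{Co2} and \cite[chap.~III]{CD}.

(L2) On Banach representations that are residually of finite length, $\V$ is fully faithful
modulo finite-dimensional representations \cite[chap.~III]{CD}.

For $V$ of dimension $2$ and determinant $\delta\epsilon$, let $\Pi^{\min}_p(V)$ be the
representation with $\V(\Pi^{\min}_p(V))=V$ that has no nonzero finite-dimensional subobject or
quotient. Following \cite[rem.~2.1]{CW}, we put $\Pi_p(V)=\Pi_p^{\min}(V)$, except when $V$ is a
nonsplit extension with subobject $\eta$ and quotient $\eta\epsilon$. In that case $\Pi_p(V)$ is
the universal extension of copies of $\eta\circ\det$ by $\Pi_p^{\min}(V)$. We shall see that the
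split case $\eta\oplus\eta\epsilon$ never arises globally.

(L3) Banach representations of finite length decompose into blocks, indexed by the semisimple
$V$ of determinant $\delta\epsilon$ \cite{Pas,PT}. For absolutely irreducible $V$, the only
irreducible object is $\Pi_p(V)$. For reducible $V$, the irreducible objects are the constituents
of the two associated principal series. The block of $\eta\circ\det$ is that of
$\eta\oplus\eta\epsilon$. Its other irreducible objects are the continuous Steinberg
$\hSt_\eta$ and a principal series $I_\eta$, with $\V(\hSt_\eta)=\eta\epsilon$ and
$\V(I_\eta)=\eta$.

(L4) By Shapiro's lemma, $\Ext^1(\eta\circ\det,I_\eta)=0$ and
$\Ext^1(\eta\circ\det,\hSt_\eta)=\Hom(\Q_p^*,L)$. For smooth $\eta$, the valuation corresponds to
the nonsplit smooth extension. If $V$ is a nonsplit extension with subobject $\eta\epsilon$ and
quotient $\eta$, then $\eta\circ\det$ is a constituent of $\Pi_p^{\min}(V)$
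(\cite{Co2}; see \cite[rem.~2.1 and 2.6]{CW}).

(L5) For absolutely irreducible $V$, the representation $\Pi_p(V)$ has locally algebraic vectors
if and only if $V$ is de Rham with distinct weights. These vectors are then given by the
classical correspondence and the weights \cite[th.~1.3]{CDP}.

\section{Injectivity of the Kirillov model}\label{kir}
We first recall the construction of \cite[chap.~8 and~9]{CW}. We work over $\C_p$ rather than
over a spherically complete field, so that $G_{\Q_p}$ acts.

\subsection{The functional $\alpha$}
Fix $\iota:\Qbar\to\C_p$. A class $v\in H^1(Y(N)_{\Qbar},\Z/p^n)$ extends to $X(Np^n)$. It can
therefore be pulled back, through the Tate curve, to the perfectoid disc
$\mathscr D_r={\rm Spa}\,\C_p\langle(q/p^r)^{\Q_{\ge0}}\rangle$, for any rational $r>0$. By
tilting and Artin--Schreier--Witt theory,
$$H^1_{\text{\'et}}(\mathscr D_r,\Z/p^n)=W_n(\O(\mathscr D_r)^\flat)/(\varphi-1).$$
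Put $\tilde p=[p^\flat]$ and $\tilde q=[q^\flat]$. Represent $v$ by
$f=\sum_{i\ge0}c_i\tilde q^i$, with $c_i\in W_n(\C_p^\flat)$ and $c_i\tilde p^{ri}\to0$, and set
$$\alpha_r(v)=\sum_{k\in\Z}\varphi^{-k}(c_{p^k})\ \in\
W_n(\C_p^\flat)\big/\tilde p^{-r}W_n(\O_{\C_p^\flat}).$$
The sum is finite and vanishes on the image of $\varphi-1$. The $\alpha_r(v)$ define an element
$\alpha(v)$ of the projective limit over $r\to0$, and this limit contains $\tA^-/p^n$.

Put $\tilde{\bf e}(b)=[({\bf e}(b/p^k))_k]$ for $b\in\Ai$. Then \eqref{qact} gives
\begin{equation}\label{equi}
\alpha(u(b)v)=\tilde{\bf e}(b)\alpha(v),\quad\alpha(a(p)v)=\varphi(\alpha(v)),\quad
\alpha(a(\epsilon_\A(\sigma))\sigma v)=\sigma(\alpha(v)),
\end{equation}
where $p\in\Q^*$ is embedded diagonally and $\sigma\in G_{\Q_p}$.

The element $[\xi^{p^2}]-1$ is divisible by some $\tilde p^{r}$ in $W_n(\O_{\C_p^\flat})$, so it
multiplies the projective limit into $\tA^-/p^n$. As $u(p^2)-1$ is surjective on cohomology,
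$\alpha$ takes its values in $\tA^-/p^n$. Passing to the limit over $n$ and extending scalars, we
obtain
$$\alpha:H(L/\O)\to\tA^-\otimes_{\Z_p}L/\O .$$

\begin{lemm}\label{disc}
Let $v\in H(\F_p)$. If $\alpha(a(i)v)=0$ for all $i\in\Q_{>0}$, then $v$ vanishes on every
$\mathscr D_r$.
\end{lemm}
\begin{proof}
On $\mathscr D_r$, the image of $\varphi-1$ contains the constants and the topologically
nilpotent elements. So we can take for $f$ a finite sum $\sum c_i\tilde q^i$ whose exponents are
positive and distinct modulo $p^\Z$. The hypothesis says that $c_i\tilde p^{ri}$ is integral.
Hence $f$ is topologically nilpotent on $\mathscr D_{r'}$ for every $r'>r$, and $r$ is arbitrary.
\end{proof}

\subsection{Unbounded denominators}
We use the following theorem \cite[th.~1.0.1 and rem.~6.3.1]{CDT}. \emph{A modular form for a
finite index subgroup of ${\bf SL}_2(\Z)$, meromorphic at the cusps, whose expansion at $\infty$
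lies in $\O_{k}[[q^{1/N}]]$ for a number field $k$, is modular for a congruence subgroup.}

\begin{prop}\label{inj}
Let $v\in H(L/\O)$. If $\alpha(a(x)\sigma v)=0$ for all $x\in\Aidu$ and $\sigma\in G_\Q$, then
$v=0$.
\end{prop}
\begin{proof}
We may assume $v\in H(\F_p)$. The group $a(\cZ^*)$ permutes the geometric components
transitively and preserves the hypothesis. So it suffices to treat the component $X(N)^0$
containing $\infty$. There $v$ is given by an \'etale $\Z/p$-torsor $X'\to X(N)^0$ over $\Qbar$,
which we may assume connected.

Choose a point of $X'$ above $\infty$, and a function $f$ on $X'$, regular away from the cusps,
that generates the function field over that of $X(N)^0$. Multiplying by an integer, we may assume
that $f$ is integral over $\Z[j]$. Its expansion at the chosen point lies in $k((q^{1/N}))$ for a
number field $k$.

Let $\iota':\Qbar\to\C_\ell$ be an embedding. We claim that $\iota'(f)$ converges for $0<|q|<1$.
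It is enough to show that the torsor splits over each closed disc $|q|\le c<1$, after adjoining
some root of $q$.

$\bullet$ If $\ell\ne p$, this is Kummer theory: a closed disc has trivial Picard group, and its
units are $p$-th powers.

$\bullet$ If $\ell=p$, write $\iota'=\iota\circ\sigma$. The pull-back of $v$ along $\iota'$ is
the pull-back of $a(\epsilon_\A(\sigma))\sigma v$ along $\iota$. It vanishes on $\mathscr D_r$ by
Lemma~\ref{disc}. Finite \'etale covers of $\mathscr D_r$ and their sections come from a finite
level, so the torsor splits at a finite level.

On the punctured disc we have $|j|=|q|^{-1}$. The integral equation for $f$ therefore gives
$|\iota'(f)|\le|q|^{-m}$, with $m$ independent of $\iota'$. So the coefficients of $f$ are
integral at every finite place. By the theorem above, $\Delta^mf$ is a congruence form. Thus $X'$
is dominated by a congruence curve, and $v$ dies in the tower.
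\end{proof}

\begin{coro}[Ihara's lemma]\label{ihara}
For $\ell\ne p$, no nonzero vector of $\hH_S$ is fixed by $u(\Q_\ell)$.
\end{coro}
\begin{proof}
Let $v\in H(L/\O)$ be fixed by $u(\Q_\ell)$. Then $\alpha(a(x)\sigma v)$ is killed by
$\tilde{\bf e}(xb)-1$ for all $b\in\Q_\ell$, and this is a unit for suitable $b$. So $v=0$.
Apply this to the images of all the multiples of a vector of $\hH_S$.
\end{proof}

\section{Completed cohomology and its factorization}\label{facto}
For $v\in M$, the map $\kappa(v):e\mapsto\alpha(ev)$ factors through a finite quotient of $E$. It
is thus an element of $\tA^-\otimes_{\Z_p}E^\vee$. The module $M$ is fixed by $a(\Z_\ell^*)$ for
every $\ell\ne p$. By \eqref{equi}, we therefore have a map of $E[P]$-modules
$$\kappa:M\to(\tA^-\otimes E^\vee)^\H .$$

\begin{lemm}\label{kinj}
$\kappa$ is injective.
\end{lemm}
\begin{proof}
The kernel $N$ is stable under $E[P]$. By Proposition~\ref{inj}, it suffices to show that
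$\alpha(a(x)v)=0$ for all $v\in N$ and $x\in\Aidu$. Since $N$ is $P$-stable, we may assume
$x_p=1$.

For $\ell\ne p$, invariance under $u(\Z_\ell)$ gives the vanishing if $x_\ell\notin\Z_\ell$. For
$\ell\in\Sigma$, the relation $\sum_iu(i/\ell)v=0$ gives it if $x_\ell\in\ell\Z_\ell$. For
$q\notin S$ and $x_q\in\Z_q$, we have
$$\alpha(a(x)T_qv)=q\,\alpha(a(xq_q)v)+\alpha(a(xq_q^{-1})S_qv),$$
where $q_q$ denotes $q\in\Q_q^*$. Induction on $\sum_{q\notin S}v_q(x_q)$ reduces us to
$x\in\cZ^*$. Then $\alpha(a(x)v)=\alpha(v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We have $M=M(U)$ by Lemma~\ref{adm}. So Proposition~\ref{desc} gives $\kappa(M)=\K(W')$, where
$W'\subset E^\vee$ is the orthogonal of
$$I=\{e\in E:\ \alpha(eM)=0\}.$$
We must show that $I=0$. The set $I$ is a right ideal, and it is stable under left multiplication
by $G_{\Q_p}$.

Let $\pi\in\mathscr X^+$ belong to $\m$. The image of $E$ spans a central simple algebra $E_\pi$
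of degree $2$ over the coefficient field of $\pi$. As $\rho_\pi|_{G_{\Q_p}}$ is absolutely
irreducible, $G_{\Q_p}$ already spans $E_\pi$ over that field. The image of $I$ thus spans a
two-sided ideal, which is $0$ or $E_\pi$.

In the second case, some $e\in I$ acts on $\hH_\pi$ as a power of $p$. The image $M_\pi$ of
$\Phi(\hH_\pi)$ in $M$ is nonzero, divisible and $E$-stable. So
$\alpha(M_\pi)=\alpha(eM_\pi)=0$, and hence $\kappa(M_\pi)=0$. This contradicts
Lemma~\ref{kinj}. Therefore $I$ has zero image in every $E_\pi$, and $I=0$ by
Lemma~\ref{hecke}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A'}]
By \cite[th.~13.13]{CW}, the rational isomorphism $\iota_T$ satisfies
$\K_H^\GG\circ\iota_T=\K^\GG_{\rm Aut}$, where these are the two Kirillov models of that paper.
The second is an isometry \cite[prop.~3.36]{CW}. The values of $\K_H^\GG(v)$ include all the
$\alpha(a(x)\sigma v)$. By Proposition~\ref{inj}, $\K_H^\GG$ is injective modulo the maximal
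ideal of $\O$, so it is an isometry too.
\end{proof}

\section{Local-global compatibility}\label{eigen}
In this chapter $\rho$ is absolutely irreducible and promodular of level $S$, with Hecke character
$x$ and maximal ideal $\m$. Put $V=\rho^*|_{G_{\Q_p}}$ and
$$\B_S=\Hom_{G_\Q}(\rho,\hH_S),\qquad B_S=\Phi(\B_S)=\Hom_E(\rho,\hM).$$
The last equality holds by Lemma~\ref{hecke}. The central character of $B_S$ is
$\delta=\epsilon^{-1}\det V$.

We may enlarge $L$. Indeed, $\Hom$ spaces between Banach representations of finite length are
finite dimensional, so the existence of an isomorphism descends. We may also twist $\rho$ by a
character $\eta$ of $G_{\Q,S}$. Cup product with $H^0$ shows that this twists $\B_S$ by
$\eta^{-1}\circ\det$.

\subsection{The component at $p$}
Write $B$ for $B_S$.

\begin{lemm}\label{VB}
$B$ is residually of finite length, has no nonzero finite-dimensional subrepresentation, and
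satisfies $\V(B)\cong V$.
\end{lemm}
\begin{proof}
Choose a cyclic lattice $E/J\subset\rho$, with $J$ a left ideal, and let $V_0\subset V$ be the
dual lattice. Then $B=\hM[J]$ and $(E/J)^\vee=V/V_0$. By Theorem~\ref{A}, $M[J]$ is the
intersection of $M$ with $\tA^-\otimes V/V_0$, and it contains the divisible module $\K(V/V_0)$.

If $B^\circ$ is the unit ball of $B$, then $B/B^\circ$ is the maximal divisible submodule of
$M[J]$. Taking $p^n$-torsion, we find for $B_n=B^\circ/p^n$ that
$$\K(V_0/p^n)\subset B_n\subset(\tA^-\otimes V_0/p^n)^\H .$$
So $B_n$ has no $U$-invariants, and $B_n(U)=\K(V_0/p^n)$ by Proposition~\ref{desc}. In particular
$B$ has no finite-dimensional subrepresentation.

Proposition~\ref{desc} attaches a submodule $W'\subset V_0/p^n$ to each subrepresentation of
$B_n$, and there are finitely many such $W'$. If $N_1\subset N_2$ have the same $W'$, then $U$
acts trivially on $N_2/N_1$, and hence so does ${\bf SL}_2(\Q_p)$. This quotient is admissible
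with a central character, so it is finite. Thus $B_n$ is noetherian. It is artinian by
admissibility, so it has finite length.

Now (L1) and Corollary~\ref{ff} give $\V(B_n)\cong V_0/p^n$ for all $n$. By compactness,
$\V(B)\cong V$.
\end{proof}

\begin{prop}\label{atp}
$B\cong\Pi_p(V)$.
\end{prop}
\begin{proof}
By (L2), the smallest closed subrepresentation $B^{\min}$ of finite codimension in $B$ is
$\Pi_p^{\min}(V)$. Suppose that $B$ has a constituent $\eta\circ\det$. The summand of $B$ in the
corresponding block is infinite dimensional, by Lemma~\ref{VB}. By (L3) and the value of
$\det V$, we get $V^{\rm ss}=\eta\oplus\eta\epsilon$. For all other $V$ we are therefore done.
Assume now that $V^{\rm ss}=\eta\oplus\eta\epsilon$, and twist so that $\eta$ is unramified.

$\bullet$ \emph{Suppose that $V$ contains $\eta\epsilon$.} By (L2), $B$ contains $\hSt_\eta$,
hence the smooth representation $\St\otimes\eta$. So $\rho$ is classical of weight $2$, and the
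smooth vectors of $B$ are exactly $\St\otimes\eta$. In particular $V$ is semistable and not
crystalline, so it is not split.

Let $B'\subset B$ be the preimage of the largest finite-dimensional subrepresentation of
$B/\hSt_\eta$. By (L4), $B/B'=I_\eta$. The quotient $B'/\hSt_\eta$ is $(\eta\circ\det)^{\oplus r}$,
and it defines a subspace of dimension $r$ in $\Hom(\Q_p^*,L)$. This subspace does not contain
the valuation, because the smooth vectors of $B$ are irreducible. So $r\le1$. Since
$\eta\circ\det$ already occurs in $B^{\min}$, we conclude that $B=B^{\min}$.

$\bullet$ \emph{Suppose that $V$ is nonsplit with subobject $\eta$.} Then $V$ is not de Rham. So
$B$ has no smooth vectors, and there is a Hecke operator $h$ that kills
$\hH(K^p)^{K_2}=H^1(Y(K^pK_2)_{\Qbar},L)$ with $x(h)\ne0$. By admissibility, $B$ is the kernel of
finitely many elements of $J$, so $\hM/B$ embeds Hecke-equivariantly in a power of $\hM$. In the
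exact sequence
$$(\hM/B)^{K_2}\to H^1(K_2,B)\to H^1(K_2,\hM),$$
the first term is killed by $h$. The last term embeds in $H^3(K_2,\hH^0(K^p))$, so it is killed
by every $\theta_q$. For suitable $q$, the operator $h\theta_q$ acts on $B$ by a nonzero scalar.
Hence $H^1(K_2,B)=0$.

It follows that every extension of $\eta\circ\det$ by $B$ has a nonzero smooth vector, and its
smooth vectors split it. So $\Hom(\eta\circ\det,B)$ and $\Ext^1(\eta\circ\det,B)$ both vanish.
The quotient $B/B^{\min}$ is a sum of copies of $\eta\circ\det$, and we obtain
$$\Hom(\eta\circ\det,B/B^{\min})\xrightarrow{\ \sim\ }\Ext^1(\eta\circ\det,B^{\min}).$$
This says that $B$ is the universal extension.
\end{proof}

\subsection{The components at $\ell\ne p$}
For $\ell\in\Sigma$, let $r_\ell$ be the semisimplification of the restriction of $\rho^*$ to the
Weil group at $\ell$, and let $\W_\ell=\Pi_\ell^\cl(r_\ell)$. This equals $\Pi_\ell^\cl(\rho^*)$
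unless $\rho$ has nonzero monodromy at $\ell$.

\begin{lemm}\label{whit}
There is a natural equivariant injection
$\B_S\hookrightarrow(\otimes_{\ell\in\Sigma}\W_\ell)\otimes B_S$ that induces the identity after
applying $\Phi$.
\end{lemm}
\begin{proof}
We treat one prime $\ell$ at a time, over $\overline L$. For $\tau$ in the Weil group, the
Bernstein centre contains an element $z_\tau$ that acts on each irreducible representation by the
trace of $\tau$ on its parameter \cite[\S\,3]{Sch}. The $z_\tau$ separate the Bernstein
components and generate the centre of each one. Indeed, the centre is a ring of Laurent
polynomials in the unramified twists, and one obtains generators of it by averaging traces over
cosets of inertia.

The operators $z_\tau$ and $t(\tau^{-1})$ agree on the $\hH_\pi$, hence on $\hH_S$ by
Lemma~\ref{dense}. So $\B_S$ lies in the category $\mathscr C$ of smooth representations killed
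by the maximal ideal $\mathfrak n$ of the centre attached to $r_\ell$.

In $\mathscr C$, the exact functor $X\mapsto\Phi_\ell(X)^*$ is represented by the space of
Whittaker functions killed by $\mathfrak n$. By uniqueness of Whittaker models, this space is the
injective envelope of the generic irreducible object. We claim that it is $\W_\ell$. By the
theory of types, $\mathscr C$ is the category of modules over $\overline L$, or over the
$4$-dimensional quotient by $\mathfrak n$ of the Iwahori--Hecke algebra. If $\W_\ell$ is
irreducible, this algebra is simple and the claim is clear. Otherwise it has two simple modules,
both of dimension $1$, whose injective envelopes have total dimension $4$. These envelopes must
then be the two nonsplit principal series, and the claim follows.

As $\W_\ell$ is admissible, we get a natural map $X\to\W_\ell\otimes\Phi_\ell(X)$ for
$X\in\mathscr C$. Its kernel is killed by $\Phi_\ell$, so it is fixed by $u(\Q_\ell)$. For
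$X\subset\B_S$, the kernel is zero by Corollary~\ref{ihara}.
\end{proof}

The next lemma is Mazur's principle \cite{Ri}. Its use in completed cohomology goes back to
Newton \cite{Ne}.

\begin{lemm}\label{mazur}
Let $\ell\in\Sigma$. If $\rho^*|_{G_{\Q_\ell}}=\eta\oplus\eta\epsilon$ with $\eta$ unramified,
then $\rho$ is promodular of level $S\smallsetminus\{\ell\}$.
\end{lemm}
\begin{proof}
We have $B_S\ne0$, so $\B_S$ contains $\St\otimes\eta$ by Lemma~\ref{whit}. Hence a lattice
$\rho^\circ$ of $\rho$ embeds in the integral completed cohomology of a tame level that is
Iwahori at $\ell$. Call this embedding $f$.

Let $Y_0$ be the Deligne--Rapoport model over $\Z_\ell$ of the corresponding curves, and let $Y$
be the model with maximal level at $\ell$. The special fibre of $Y_0$ consists of two copies of
that of $Y$, crossing at the supersingular points, and $Y_0$ is regular. Take coefficients in
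$\O/p^n$ and pass to the limit over $K_p$. With $\mathscr S$ the module of functions on the
supersingular points, we have Hecke-equivariant exact sequences
\begin{gather*}
0\to H^1(Y_{0,\overline\F_\ell})\to H^1(Y_{0,\Qbar_\ell})\to\mathscr S(-1),\\
H^0(Y_{\overline\F_\ell})^2\to\mathscr S\to H^1(Y_{0,\overline\F_\ell})\to
H^1(Y_{\overline\F_\ell})^2 .
\end{gather*}
By the Picard--Lefschetz formula, monodromy is given by the composite
$H^1(Y_{0,\Qbar_\ell})\to\mathscr S(-1)\cong\mathscr S\to H^1(Y_{0,\overline\F_\ell})$. Since
$\rho$ is unramified at $\ell$, the image of $f$ in $\mathscr S$ comes from $H^0$. It is
therefore killed by $\theta_q$. Choose $q$ with $x(\theta_q)\ne0$. Then $f'=x(\theta_q)f$ takes
its values in $H^1(Y_{0,\overline\F_\ell})$, for every $n$.

Suppose that $f'$ has zero image in $H^1(Y_{\overline\F_\ell})^2$ for every $n$. Then it takes
its values in the image of $\mathscr S$. On supersingular points, ${\rm Frob}_\ell^2$ acts as a
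central element of $\GG(\Ai)$, and the centre acts on $f$ by scalars. So
$\rho({\rm Frob}_\ell)^2$ is scalar. This is impossible, since its eigenvalues have ratio
$\ell^2$.

Hence $x$ occurs in completed cohomology of a tame level that is maximal at $\ell$. By
Chebotarev's theorem, the operators away from $S$ generate $\TT_{S\smallsetminus\{\ell\}}$
topologically, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Twist by a Dirichlet character so that $\eta$ is unramified whenever
$r_\ell=\eta\oplus\eta\epsilon$. Among the primes $\ell\in\Sigma$ with $r_\ell$ of this form, let
$\Sigma_0$ be the set of those where $\rho$ is unramified, and $\Sigma_1$ the set of the others.

For $\ell\in\Sigma_1$, the space $\B_S$ has no $\GG(\Z_\ell)$-invariants, since $\rho$ is
ramified at $\ell$. So it maps to zero when $\W_\ell$ is replaced by its quotient
$\eta\circ\det$. Lemma~\ref{whit} therefore gives
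$$\B_S\subset\pi_\Sigma\otimes B_S,\qquad
\pi_\Sigma=\otimes_{\ell\in\Sigma}\Pi_\ell^\cl(\rho^*).$$

Let $v\in\pi_\Sigma$ be the product of the spherical vectors at $\Sigma_0$ and of the Kirillov
vectors ${\bf 1}_{\Z_\ell^*}$ elsewhere. It generates $\pi_\Sigma$. By Lemma~\ref{mazur}, $\rho$
is promodular of level $S_0=S\smallsetminus\Sigma_0$. The inclusion above maps $B_{S_0}$
injectively into $v\otimes B_S$. By Proposition~\ref{atp}, both are isomorphic to $\Pi_p(V)$,
which has finite length. So the image is all of $v\otimes B_S$, and
$$\B_S=\pi_\Sigma\otimes B_S\cong\pi_\Sigma\otimes\Pi_p(V).$$
For $S\subset S'$, the space $\B_S$ consists of the vectors of $\B_{S'}$ that are spherical
outside $S$. Passing to the limit over $S$ gives \eqref{lg}.
\end{proof}

\section{Promodularity}\label{pro}
In this chapter $p$ is odd. The aim is to find a good classical point on a component of the
deformation space through $\rho$. From there we conclude as in \cite{Bo,Zh2}. We find the point
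by counting dimensions on the $\GG(\Q_p)$ side, in the spirit of \cite{GN,Pan1}, instead of
intersecting loci in a local deformation ring that may be singular.

\subsection{The results used}\label{inputs}
Let $\bar t$ be an odd two-dimensional residual pseudo-character of $G_{\Q,S}$, and $\chi$ a lift
of its determinant. Let $R$ and $R_p$ be the pseudo-deformation rings of $\bar t$ and
$\bar t|_{G_{\Q_p}}$ with determinant $\chi$.

(FM) \emph{An odd irreducible two-dimensional representation of $G_{\Q,S}$ that is de Rham at
$p$ with distinct weights is modular up to twist} \cite[th.~1.0.2]{Zh1}. This completes work of
Skinner--Wiles, Kisin, Emerton, Hu--Tan, Tung and Pan.

(Fin) \emph{Let $2\le k\le p+1$, and assume $\chi=\epsilon^{k-1}$ on inertia at $p$. Let $R_p^k$
be the reduced quotient of $R_p$ defined by the closure of the semisimple crystalline points with
Hodge--Tate weights those of $1\oplus\epsilon^{k-1}$. Then $R\otimes_{R_p}R_p^k$ is finite over
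$\O$.}

If $\bar t|_{G_{\Q_p}}$ is reducible, these crystalline points are all reducible
\cite[th.~5.2.1]{Be}, so (Fin) follows from the finiteness of the ordinary deformation space over
weight space. That is \cite[th.~5.1.1 and 6.1.1]{Pan1} for reducible $\bar t$, and
\cite[app.~A]{Zh2} for irreducible $\bar t$. If $\bar t|_{G_{\Q_p}}$ is irreducible, (Fin) is a
case of the fixed-type finiteness theorem of \cite[app.~A]{Zh2}.

(Sel) \emph{If $\rho'$ comes from a newform of weight $\ge2$ without complex multiplication by a
subfield of $\Q(\mu_{p^\infty})$, then $H^1_f(\Q,\ad^0\rho')=0$} \cite{NT}.

(Dim) \emph{Every component of the Hecke algebra of $p$-adic modular forms of tame level $N$ has
dimension $\ge4$} (the infinite fern \cite[\S\,2]{Em4}). If $N$ is supported in $\Sigma$, this
algebra is a quotient of $\TT_S$. Up to twist, every newform of level $Np^r$ defines a point of
it.

(PT) Put $\delta=\epsilon^{-1}\chi|_{G_{\Q_p}}$. Consider the category dual to the block of
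locally finite smooth representations of $G$, with central character $\delta$, attached to
$\bar t|_{G_{\Q_p}}$. Let $\P$ be the sum of the projective envelopes of its irreducible objects,
and $\P'$ the sum for the infinite ones. By \cite{PT}, $R_p$ acts centrally on this category,
$\End(\P)$ is finite over $R_p$, and $\End(\P')[1/p]$ is faithful over $R_p[1/p]$. The fibre of
$\P$ at a closed point $y$ of $R_p[1/p]$ is dual to a Banach representation $\Pi_y$ of finite
length in the block of $y$. Finally, $\P$ is projective over $\GG(\Z_p)$, with fixed central
character \cite{EP1}.

\subsection{An admissible representation}
Let $\rho$ be as in Theorem~\ref{C}. Promodularity of level $S$ is invariant under twisting, so we
may assume that $\delta$ is trivial on $1+p\Z_p$, where $\chi=\det\rho$. We enlarge $L$ as
needed.

The completion of $R[1/p]$ at $\rho$ is the deformation ring of $\rho$ with determinant $\chi$.
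Since $\rho$ is odd, it has dimension $\ge h^1(\ad^0\rho)-h^2(\ad^0\rho)=2$. So $\rho$ lies on an
irreducible component $\Spec A$ of $\Spec R$, where $A$ is a domain of characteristic $0$ and
dimension $\ge3$. Put
$$N=A\,\widehat\otimes_{R_p}\P,\qquad\Lambda=\Z_p[[K_2/(1+p^2\Z_p)]].$$
The ring $\Lambda$ is a noetherian domain of dimension $4$.

\begin{lemm}\label{fg}
$A$ is finite over $R_p$, and $N$ is finitely generated over $\Lambda$.
\end{lemm}
\begin{proof}
Let $K=\GG(\Z_p)$, and let $\sigma$ be a Serre weight with central character $\bar\delta$. As $p$
is odd, $\sigma$ lifts to $\tau={\rm Sym}^{k-2}\otimes(\eta\circ\det)$ with central character
$\delta$, where $2\le k\le p+1$ and $\eta$ is a continuous character of $\Z_p^*$.

The module $\P\otimes_{\O[[K]]}\tau$ is finite over $R_p$, because $\P/\m_{R_p}\P$ has finite
length. It is $\O$-flat by projectivity. So its support is the closure of its points $y$ of
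characteristic $0$. At such a point, some constituent of $\Pi_y$ contains $\tau$. Then $y$ is the
twist by $\eta$ of a crystalline point of $R_p^k$. This follows from (L5) if $y$ is irreducible,
and from the description of the locally algebraic vectors of a principal series otherwise.

View $\eta$ as a global character and apply (Fin) to the twisted deformation problem. We find
that $N\otimes_{\O[[K]]}\sigma$ is finite, for every $\sigma$. Thus $N^\vee$ has finite
$K$-socle, so it is admissible. Taking $\sigma$ with $\P\otimes_{\O[[K]]}\sigma\ne0$ shows also
that $A/\m_{R_p}A$ is finite.
\end{proof}

\begin{lemm}\label{rank}
$N$ has positive rank over $\Lambda$.
\end{lemm}
\begin{proof}
Let $d(X)\le4$ be the dimension of a finitely generated $\Lambda$-module $X$. It is $0$ only if
$X$ is finite, and it is $4$ only if $X$ has positive rank. If $f$ is an injective endomorphism
of $X$, additivity of multiplicities gives $d(X/fX)\le d(X)-1$.

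Choose a chain of primes $0=\p_0\subsetneq\p_1\subsetneq\p_2\subsetneq\p_3$ in $A$. Put
$X_{-1}=N$, and let $X_i$ be the quotient of $X_{i-1}/\p_iX_{i-1}$ by its $A/\p_i$-torsion. This
torsion is finitely generated over $\Lambda$, so it is killed by a single nonzero element of
$A/\p_i$.

The functor $\Hom(\P',-)$ is exact, and by (PT) it sends $N$ to a finite faithful $A$-module. By
induction, it sends $X_i$ to a finite faithful $A/\p_i$-module. In particular $X_3$ has an
infinite irreducible subquotient, so $d(X_3)\ge1$. For $0\le i\le2$, an element of
$\p_{i+1}\smallsetminus\p_i$ acts injectively on $X_i$ and kills $X_{i+1}$. Hence
$d(X_i)\ge d(X_{i+1})+1$, and $d(N)\ge4$.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Let $\Pi=\Hom_\O^{\rm cont}(N,L)$. By Lemma~\ref{rank} there is a nonzero map $N\to\Lambda$. It
gives a nonzero $K_2$-equivariant map $\mathscr C(K_2/(1+p^2\Z_p),L)\to\Pi$.

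Take $\beta\in{\bf M}_2(\F_p)$ of trace $0$ with irreducible characteristic polynomial, and a
nontrivial character $\psi$ of $\F_p$. Let $\psi_\beta$ be the character
$1+p^2X\mapsto\psi(\tr\beta X)$ of $K_2$. An irreducible smooth representation of $G$ containing
$\psi_\beta$ is supercuspidal. Its parameter is induced from a character $\theta$ of the
unramified quadratic extension, and $\theta/\theta^c$ is wildly ramified \cite{BH}.

By Lemma~\ref{dense}(i), $\Hom_{K_2}(\psi_\beta\otimes W,\Pi)\ne0$ for some algebraic $W$. This
space is finite dimensional by Lemma~\ref{fg}, so it contains an eigenvector for $A$. Let $y$ be
the corresponding point of $A[1/p]$, and $\rho_y$ its Galois representation. Some constituent of
$\Pi_y$ contains $\psi_\beta\otimes W$, and such a constituent cannot come from a principal
series. By (L3) and (L5), $\rho_y|_{G_{\Q_p}}$ is irreducible and de Rham with distinct weights,
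with parameter as above. By (FM), $\rho_y$ is modular up to twist. Since $\theta/\theta^c$ is not
quadratic on inertia, $\rho_y$ is not induced from the quadratic subfield of
$\Q(\mu_{p^\infty})$. So (Sel) applies to it.

For $\ell\in\Sigma$ we have $H^1(G_{\Q_\ell},\ad^0\rho_y)=H^1_f$, since the local components of a
cusp form are generic. At $p$, the space $H^1$ has dimension $3$ and $H^1_f$ has dimension $1$.
Hence (Sel) gives $h^1(G_{\Q,S},\ad^0\rho_y)\le2$. As $A[1/p]$ has dimension $\ge2$ at $y$, the
ring $R[1/p]_y$ is regular of dimension $2$. In particular it equals $A[1/p]_y$.

By (Dim), $\TT_S[1/p]$ has dimension $\ge3$ at $y$. The space of determinants is a smooth curve,
so fixing the determinant imposes one equation near $y$. The resulting local ring is a quotient
of the domain $A[1/p]_y$, and it has dimension $\ge2$. It is therefore equal to $A[1/p]_y$. Thus
the generic point of $\Spec A$, and with it all of $\Spec A$, lies in $\Spec\TT_S$. In particular
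$\rho$ is promodular of level $S$.\qed

\end{document}
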